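\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lma}[thm]{Lemma}
\newtheorem{prp}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\V}{\mathbf{V}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\q}{\mathfrak{q}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\REnd}{\operatorname{REnd}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Aug}{\operatorname{Aug}}
\newcommand{\Der}{\operatorname{Der}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\cone}{\operatorname{cone}}

\title[Finiteness of exact Lagrangian fillings]
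{Rational SFT, augmentation varieties, and finiteness of exact Lagrangian fillings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We strengthen the two comparisons made by Ekholm in \cite{E} for an exact
Lagrangian filling $L$ of a Legendrian submanifold $\Lambda$. The
identification of rational SFT with linearized contact cohomology needs no
monotonicity condition, and it extends to fillings with several components.
For Legendrian spheres, the Seidel isomorphism with the homology of $L$
persists at the generic point of any component of the augmentation variety
through the point given by $L$. An integral version of this rigidity gives our
main result. If $\Lambda$ is any closed Legendrian submanifold of $S^{2n-1}$
or $J^1(\R^{n-1})$, then its spin fillings of Maslov class zero have only
finitely many integral cohomology rings, and for $n\ge5$ the simply connected
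ones have only finitely many diffeomorphism types.
\end{abstract}

\maketitle

\section{Introduction}\label{S:intr}
Let $X$ be an exact symplectic $2n$-manifold with cylindrical ends, let $Y$ be
the contact manifold at its convex end, and let $\Lambda\subset Y$ be a closed
Legendrian submanifold. Let $L\subset X$ be an embedded exact Lagrangian
submanifold which, outside a compact set, is the positive half cylinder over
$\Lambda$. Holomorphic disks with boundary on $L$ define an augmentation
$\epsilon_L$ of the contact homology algebra of $\Lambda$, and thereby
linearized contact homology $LCH_*(\Lambda;\epsilon_L)$ and cohomology
$LCH^*(\Lambda;\epsilon_L)$. We keep the standing conventions of Ekholm's paper
\cite{E}: the manifold $X$ is simply connected, has good ends and has $c_1=0$,
the Maslov class of $L$ vanishes, and Reeb chords are non-degenerate whenever
they are counted.

In \cite{E}, linearized contact cohomology is compared with two other
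invariants. The first is the rational SFT $E_r(X,L)$ of \cite{E-JEMS}, an
inverse limit of the spectral sequences of the action truncations of a filtered
$\Z_2$-complex $\V(X,L)$. By \cite[Theorem 1.1]{E} the natural map
$LCH^*(\Lambda;\epsilon_L)\to E_1^*(X,L)$ is an isomorphism, provided that $L$
is connected and that the degrees of Reeb chords grow at least linearly with
their action (the \emph{monotonicity condition}). Both hypotheses can be
removed. Let $L_1,\dots,L_k$ be the components of $L$, taken as its pieces, and
let $\Lambda_i$ be the end of $L_i$. Write $LCH_{ij}$ for the summand of
$LCH_*(\Lambda;\epsilon_L)$ which comes from chords from $\Lambda_i$ to
$\Lambda_j$.

\begin{thm}\label{t:sft}
With no monotonicity condition, $\{E_r(X,L)\}$ is the spectral sequence of the
filtered complex $\V(X,L)$. At filtration level $p$ its first page is
\[
\bigoplus_{(i_1,\dots,i_p)}
\Hom\bigl(LCH_{i_1i_2}\otimes LCH_{i_2i_3}\otimes\dots\otimes LCH_{i_pi_1},\,\Z_2\bigr),
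\]
where the sum is over sequences of distinct indices up to cyclic permutation.
In particular, if $L$ is connected then
$LCH^*(\Lambda;\epsilon_L)\to E^*_1(X,L)$ is always an isomorphism.
\end{thm}

Theorem \ref{t:sft} is proved in Section \ref{s:pfsft}. The argument is formal,
and most of this paper concerns the second comparison. From now on, except in
Section \ref{S:sft}, $X$ is either $\C^n$ or the symplectization
$J^1(\R^{n-1})\times\R$, with $n\ge2$. A \emph{filling} of $\Lambda$ is a
connected spin Lagrangian $L$ as above; thus it is embedded and exact and has
Maslov class zero. We also write $L$ for the associated compact manifold with
boundary $\Lambda$. Following Seidel, it was conjectured in
\cite[Conjecture 1.2]{E} that, in the usual grading,
\begin{equation}\label{e:seidel}
LCH^{j}(\Lambda;\epsilon_L)\cong H_{n-j-1}(L).
\end{equation}
This was proved for symplectizations by Dimitroglou Rizell \cite{DR}, extended
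to cobordisms in \cite{CDGG}, and lifted to an equivalence of
$A_\infty$-algebras by Ekholm and Lekili \cite{EL}. Counterparts for sheaves are
due to Jin and Treumann \cite{JT} and to Li \cite{Li1,Li2}.

All of these results describe $L$ in terms of an object which itself depends on
$L$. We show that much less than this object is needed. Let $\K$ be a field.
Give $S^{2n-1}$ a generic small perturbation of the standard contact form, so
that $\Lambda$ has finitely many chords in each degree \cite[Section 1]{E}, and
let $\Aug(\Lambda)$ be the affine $\K$-scheme of graded augmentations.

\begin{thm}\label{t:generic}
Let $L\subset\C^n$ be a filling of a Legendrian sphere $\Lambda$, and let $Z$ be
an irreducible component of $\Aug(\Lambda)$ containing $\epsilon_L$. Then, for
every $j$ and every point $\epsilon$ of $Z$,
\[
\dim LCH^j(\Lambda;\epsilon)\ \ge\ \dim H_{n-j-1}(L;\K),
\]
with equality on a dense open subset of $Z$. In particular the Betti numbers of
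$L$ depend only on $Z$.
\end{thm}

Theorem \ref{t:generic} is proved in Section \ref{s:pfgeneric}. Its mechanism
also works over $\Z$, where it gives our main result: the Legendrian alone
determines the following topological data of its fillings up to finite
ambiguity.

\begin{thm}\label{t:finite}
Let $\Lambda$ be any closed Legendrian submanifold of $S^{2n-1}$ or
$J^1(\R^{n-1})$.
\begin{itemize}
\item[$(1)$] The cohomology rings $H^*(L;\Z)$ of the fillings of $\Lambda$ fall
into finitely many isomorphism classes.
\item[$(2)$] The simply connected fillings of $\Lambda$ fall into finitely many
homotopy types relative to $\Lambda$.
\item[$(3)$] If $n\ge5$, they fall into finitely many diffeomorphism types
relative to $\Lambda$.
\end{itemize}
\end{thm}

\begin{cor}\label{c:loops}
Let $n\ge5$ and let $L$ be a simply connected filling of $\Lambda$. In the group
of isotopy classes of diffeomorphisms of $\Lambda$ induced by loops of
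Legendrian submanifolds, those which extend to diffeomorphisms of $L$ form a
subgroup of finite index.
\end{cor}

Part $(1)$ of the theorem is proved in Section \ref{s:pfrings}. The other parts
and the corollary are proved in Section \ref{s:pfdiffeo}.

For an arbitrary $\Lambda$, the isomorphism \eqref{e:seidel} bounds the Betti
numbers of fillings, and a refinement bounds their stable Morse numbers
\cite{DRG}. Such bounds do not limit the order of the torsion. In fact
Lipshitz and Ng \cite[Proposition 1.1]{LN} found a single Legendrian knot whose
linearized homologies over $\Z$ contain $\Z/m$ for every $m\ge2$, so even the
finiteness of the groups $H^*(L;\Z)$ is not a formal consequence of
\eqref{e:seidel}. Uniqueness theorems for the topology of fillings are known
under restrictions on $\Lambda$, see \cite{CDGG,EL,Laz}. We know of no earlier
finiteness theorem of the above kind for general $\Lambda$. The number of
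topological types can be arbitrarily large \cite{CGHS}, and there can be
infinitely many fillings up to Hamiltonian isotopy \cite{CG,Go}. The analogous
statement for contact manifolds is false: there are contact manifolds with
infinitely many homotopy types of Stein fillings \cite{OS,Oba}.

Theorem \ref{t:finite} falls short of the statement one would most like, that
all fillings of $\Lambda$ fall into finitely many homotopy types. We do not
know whether this holds when fundamental groups are allowed, nor whether the
spin assumption is needed.

The proof starts from the fact that the endomorphisms of a rank one local system
form a trivial local system. Hence the endomorphism algebra of the object given
by a filling does not change under deformation, and a scheme of finite type over
$\Z$ has room for only finitely many such algebras. To work over $\Z$ we use the
sheaf version of \eqref{e:seidel}. That fillings give open pieces of moduli
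spaces of sheaves or augmentations is an idea of \cite{STWZ}; see also
\cite{GR}. To pass from cochains to manifolds we prove relative versions of a
theorem of Campos, Petersen, Robert-Nicoud and Wierstra \cite{CPRW} and of
Sullivan's finiteness theorem \cite{Su}, following the ideas of those papers.

\section{Rational SFT and linearized contact homology}\label{S:sft}

\subsection{Admissible words}
We recall the construction of \cite[Section 2]{E}. Elements of $\V=\V(X,L)$ are
formal sums of admissible formal disks, filtered by the number of positive
punctures. As in \cite[Section 2.5]{E} we forget homotopy classes. There are no
negative punctures, so admissibility says that distinct boundary arcs lie on
distinct components of $L$. A generator with $p$ punctures is thus a cyclic word
$c_1\dots c_p$, where $c_s$ is a chord from $\Lambda_{i_s}$ to
$\Lambda_{i_{s+1}}$, the indices $i_1,\dots,i_p$ are distinct, and
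$i_{p+1}=i_1$. Only finitely many words have action below a given $\alpha$, and
they span the quotient complex $\V_{[\alpha]}$.

The differential $d^f$ glues one puncture of a word to a negative puncture of an
$h$-disk (an admissible disk in $Y\times\R$, rigid up to translation). It then
caps the other negative punctures with $f$-disks (rigid admissible disks in
$X$). The $f$-disks with one puncture define $\epsilon_L$. This augmentation
vanishes on mixed chords, so the linearized complex is a direct sum of complexes
$Q_{ij}$ with homology $LCH_{ij}$.

\subsection{Proof of Theorem \ref{t:sft}}\label{s:pfsft}
Let $W$ be the space of finite sums of words, and $W_\alpha$ the span of the
words of action less than $\alpha$. Since $d^f$ increases action, it is the
transpose of a differential on $W$ which preserves every $W_\alpha$. Thus
$\V=W^\vee$ and $\V_{[\alpha]}=W_\alpha^\vee$ as filtered complexes, where duals
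are taken degree by degree. Over a field, duality and direct limits are exact,
so they commute with forming the pages of a finite filtration. Therefore
\[
E_r(\V)=E_r(W)^\vee=\bigl(\varinjlim E_r(W_\alpha)\bigr)^\vee
=\varprojlim E_r(\V_{[\alpha]})=E_r(X,L),
\]
compatibly with the differentials.

A term of $d^f$ preserves the number of positive punctures exactly when its
$h$-disk and all of its $f$-disks have one positive puncture. The capped chords
are then pure. So the $h$-disk has a positive puncture at a chord $a$, a
negative puncture at a letter $c$ of the word, and otherwise only pure negative
punctures. Every such disk is admissible, and the count is the coefficient of
$c$ in the linearized differential of $a$. Hence the associated graded complex
of $W$ at level $p$ is $\bigoplus Q_{i_1i_2}\otimes\dots\otimes Q_{i_pi_1}$, up
to a shift of degree. The K\"unneth formula finishes the proof.\qed

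\section{Deformations of cochain algebras and of augmentations}\label{S:def}

\subsection{Twisting}
If $b$ is a Maurer--Cartan element of an $A_\infty$-algebra $E$, we write $E^b$
for the twisted algebra. For a differential graded algebra (DGA) this means that
$b\in E^1$ satisfies $db+b^2=0$, and that $E^b$ has the differential $d+[b,\cdot]$.
For a finite simplicial complex $M$ with ordered vertices, $C^*(M;R)$ denotes
simplicial cochains with the cup product.

\begin{lma}\label{l:rigid}
Let $\Bbbk$ be $\Z$ or a field. Let $E$ be an $A_\infty$-algebra over $\Bbbk$,
free of finite rank in each degree, with an $A_\infty$-quasi-isomorphism
$f\colon E\to C^*(M;\Bbbk)$. Let $(R,\m)$ be a complete Noetherian local
$\Bbbk$-algebra and let $b\in E^1\otimes\m$ be a Maurer--Cartan element.
\begin{itemize}
\item[$(1)$] There is an isomorphism of graded $R$-algebras
\[
H^*\bigl((E\otimes R)^b\bigr)\cong H^*(M;R).
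\]
\item[$(2)$] If $E$ is a DGA and $H^1(M;R/\m)=0$, then $dg+bg=0$ for some
$g\in 1+E^0\otimes\m$.
\end{itemize}
\end{lma}

\begin{proof}
The element $\beta=\sum_k f_k(b,\dots,b)\in C^1(M;\m)$ is Maurer--Cartan.
Inserting $b$ in all possible ways gives an $A_\infty$-morphism
$f^b\colon(E\otimes R)^b\to C^*(M;R)^\beta$, with $f^b_1\equiv f_1$ modulo $\m$.
The cone of $f_1$ is an acyclic complex of free $\Bbbk$-modules, so it has a
contraction $h$. If $D$ is the differential on the cone of $f_1^b$, then $Dh+hD$
is the identity modulo $\m$. It is therefore invertible in each degree, and it
is null-homotopic. So $f^b$ is a quasi-isomorphism.

Put $\rho_{vw}=1+\beta(v,w)$ for an edge $(v,w)$, and $\rho_{vv}=1$. The
Maurer--Cartan equation says that $\rho_{uw}=\rho_{uv}\rho_{vw}$ on each
triangle. The twisted differential of a $k$-cochain $x$, evaluated on
$(v_0,\dots,v_{k+1})$, is
\begin{multline*}
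\rho_{v_0v_1}x(v_1,\dots,v_{k+1})
+\sum_{i=1}^k(-1)^ix(v_0,\dots,\widehat{v_i},\dots,v_{k+1})\\
+(-1)^{k+1}x(v_0,\dots,v_k)\rho_{v_kv_{k+1}}.
\end{multline*}
Since $R$ is commutative, the formula
$(\Theta x)(v_0,\dots,v_k)=\rho_{v_0v_k}x(v_0,\dots,v_k)$ defines an isomorphism
of DGAs $\Theta\colon C^*(M;R)\to C^*(M;R)^\beta$. This proves $(1)$.

Part $(2)$ is the usual deformation argument. If $b\in E^1\otimes\m^j$, its
class in $E\otimes\m^j/\m^{j+1}$ is closed, hence equal to that of $du$ for some
$u\in E^0\otimes\m^j$. The gauge transformation
$b\mapsto\gamma b\gamma^{-1}-(d\gamma)\gamma^{-1}$ with $\gamma=1+u$ moves $b$
into $E^1\otimes\m^{j+1}$. The product of the successive gauge transformations
converges, and its inverse is the required $g$.
\end{proof}

\subsection{Proof of Theorem \ref{t:generic}}\label{s:pfgeneric}
Let $E$ be the Legendrian $A_\infty$-algebra of $(\Lambda,\epsilon_L)$. It is
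the sum of a unit and the dual of the linearized complex, a chord of degree $j$
being placed in degree $j+1$. By \cite[Theorem 4]{EL}, for a Legendrian sphere
in the boundary of a subcritical domain, $E$ is $A_\infty$-quasi-isomorphic to
the Floer cochain algebra of the closed exact Lagrangian
$\bar L=L\cup_\Lambda D^n$ obtained after attaching a handle along $\Lambda$.
The latter algebra is quasi-isomorphic to $C^*(\bar L;\K)$ \cite{Ab}. By the
definition of the operations of $E$, an element $b\in E^1\otimes\m$ is
Maurer--Cartan exactly when $\epsilon_L+b$ is an $R$-valued augmentation. In
that case $(E\otimes R)^b$ is the sum of the unit and the cochain complex
linearized at $\epsilon_L+b$.

Let $A$ be the coordinate ring of the reduced component $Z$. Linearizing at the
tautological $A$-valued augmentation gives a cochain complex $Q'$ of free
$A$-modules, of finite rank in each degree. Let $R$ be the completion of $A$ at
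$\epsilon_L$. By flatness, Lemma \ref{l:rigid}$(1)$, and Poincar\'e duality,
\[
H^j(Q')\otimes_AR\cong\widetilde H^{j+1}(\bar L;R)\cong H_{n-j-1}(L;\K)\otimes R .
\]
As $R$ is faithfully flat over the local ring of $\epsilon_L$, the generic rank
of $H^j(Q')$ is $\dim H_{n-j-1}(L;\K)$. The theorem follows from upper
semicontinuity of $\dim LCH^j(\Lambda;\epsilon)$.\qed

\section{The sheaves of fillings}\label{S:sheaves}
In this section we place all fillings of $\Lambda$ on finitely many affine
schemes of finite type over $\Z$, and apply Lemma \ref{l:rigid} there.

\subsection{Quantization}
We first make three reductions, none of which changes a filling as a manifold
with boundary $\Lambda$.

If $X=\C^n$, fix a closed ray from the origin whose direction is not in
$\Lambda$. Since $n+1<2n$, a compactly supported Hamiltonian perturbation makes
$L$ disjoint from the ray. The complement of the ray is the symplectization of
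$S^{2n-1}-\{\mathrm{pt}\}\cong J^1(\R^{n-1})$. So we may take
$X=J^1(\R^{n-1})\times\R$. Next, after a contact isotopy, $\Lambda$ is real
analytic \cite[Section 4]{GPS}. Finally, we may assume that the primitive of $L$
has the same value on all components of the end. Indeed, pushing one component
along the Reeb flow for time $\eta(t)$ at height $t$, with $\eta$ compactly
supported, changes its value by $\int e^t\eta'(t)\,dt$. This can be any number,
with $\eta$ small and supported at large $t$.

Regard $J^1(\R^{n-1})$ as an open subset of the cosphere bundle of $\R^n$. A
\emph{sheaf} will mean an object of the differential graded derived category of
sheaves of abelian groups. We use the following form of the Seidel isomorphism.

\begin{thm}[{\cite[Theorem 3.17 and \S3.18]{JT}, \cite[Theorem 1.1]{Li1}, \cite{Li2}}]\label{t:quant}
For a filling $L$ there is a fully faithful functor from local systems of
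perfect complexes on $L$ to compactly supported sheaves on $\R^n$ with
microsupport at infinity in $\Lambda$. Its composition with microlocalization
along $\Lambda$ is the restriction of local systems from $L$ to $\Lambda$.
\end{thm}

The spin and Maslov conditions serve to identify microlocal sheaves with local
systems. One may apply the cited results to $\Lambda\subset J^1(S^{n-1})$. The
sheaves then vanish near $S^{n-1}\times\{-\infty\}$ and are locally constant off
the front, which gives the compact support.

Let $\F_L$ be the image of the constant system $\Z$. It is simple along
$\Lambda$ in the sense of \cite[\S7.5]{KS}, and $\REnd(\F_L)\simeq C^*(L;\Z)$ as
DGAs. For any sheaf $\F$ which is simple along $\Lambda$, the unit identifies
$\mu hom(\F,\F)|_\Lambda$ with the constant sheaf of rings $\Z$. This gives a
map of DGAs
\begin{equation}\label{e:micro}
\REnd(\F)\to C^*(\Lambda;\Z)
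\end{equation}
which, up to equivalence over $C^*(\Lambda;\Z)$, depends only on $\F$ up to
isomorphism and shift. For $\F=\F_L$ it is the restriction map
$C^*(L;\Z)\to C^*(\Lambda;\Z)$.

\subsection{A finite model}
Extend sheaves by zero to $S^n$. There is a finite triangulation of $S^n$,
depending only on $\Lambda$, for which all $\F_L$ are constructible. Sheaves
which are constructible for it are the same as derived representations of its
poset of simplices; see \cite[Chapter VIII]{KS} and \cite[Section 4]{GPS}.

Given finitely generated free graded groups $V=(V_\sigma)$, one for each
simplex, let $E=E(V)$ be the DGA with
\[
E^m=\bigoplus_{k=0}^n\ \bigoplus_{\sigma_0<\dots<\sigma_k}
\Hom^{m-k}(V_{\sigma_0},V_{\sigma_k}).
\]
The product concatenates chains and composes maps. The differential is the
alternating sum over omissions of an interior member of a chain. This is the
usual bar model: Maurer--Cartan elements $b$ of $E$ are the $A_\infty$-representations
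of the poset on $V$, the component with $k=0$ being the differential on the
stalks. Morphisms from $b$ to $b'$ are computed by the complex $E^{b,b'}$, which
is $E$ with the differential $x\mapsto dx+b'x-(-1)^{|x|}xb$. By homotopy
transfer, any constructible sheaf with stalks quasi-isomorphic to complexes on
the groups $V_\sigma$ is given by such a $b$.

\begin{lma}\label{l:bounded}
There is a finite list of $V$, depending only on $\Lambda$, such that every
$\F_L$ is, up to shift, given by a Maurer--Cartan element $b_L\in E(V)$ for some
$V$ in the list.
\end{lma}

\begin{proof}
Fix $x\in\R^n$. Choose a proper function $\phi\ge0$ which equals $|y-x|^2$ near
$x$ and has no other critical point. We may arrange that, away from $x$, the
graph of $d\phi$ meets the cone over $\Lambda$ transversely in a finite number
$N_x$ of points. Indeed, there are no intersections near $x$ by
\cite[Proposition 8.3.12]{KS}, and elsewhere we perturb $\phi$. By microlocal
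Morse theory \cite[\S5.4 and \S7.5]{KS}, the sections of $\F_L$ over
$\{\phi<t\}$ change only at these points, each time by a shift of $\Z$. So the
cone of $R\Gamma(\R^n;\F_L)\to(\F_L)_x$ is an iterated extension of $N_x$ shifts
of $\Z$.

Apply this to a point $x_0$ in the unbounded component of the complement of the
front, where the stalk vanishes. It follows that $(\F_L)_x$ is quasi-isomorphic
to a free complex of rank at most $N_x+N_{x_0}$. Thus $V$ can be chosen with
total rank bounded independently of $L$.

The components of $b_L$ have degrees between $1-n$ and $1$. If the set of
degrees occurring in $V$ has a gap of more than $n$, then $b_L$ is block
diagonal and $\F_L$ splits accordingly. Since $H^0\REnd(\F_L)=\Z$, one summand
is zero, and we discard its block. So we may assume that there are no such gaps.
After a shift, this leaves finitely many $V$.
\end{proof}

\subsection{Types of fillings}

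\begin{prp}\label{p:types}
The fillings of $\Lambda$ can be divided into finitely many types such that any
two fillings $L,L'$ of the same type have the following properties.
\begin{itemize}
\item[$(1)$] For each prime $p$ there is a faithfully flat commutative
$\Z_{(p)}$-algebra $\OO$ with an isomorphism of graded $\OO$-algebras
\[
H^*(L;\Z)\otimes\OO\cong H^*(L';\Z)\otimes\OO.
\]
\item[$(2)$] If $H_1(L;\Z)=H_1(L';\Z)=0$, then $\F_L\cong\F_{L'}$ up to shift.
\end{itemize}
\end{prp}

We will use the following remark twice. If $H$ is a finitely generated abelian
group and $\OO$ is as in $(1)$, then the $\OO$-module $H\otimes\OO$ determines
$H_{(p)}$. Indeed, $\dim p^jH/p^{j+1}H$ is the rank of the free module
$p^j(H\otimes\OO)/p^{j+1}(H\otimes\OO)$ over the non-zero ring $\OO/p$.

\begin{proof}
Fix $V$ in the list of Lemma \ref{l:bounded} and put $E=E(V)$. The
Maurer--Cartan equation defines an affine scheme $\Spec B$ of finite type over
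$\Z$, with a universal solution $\bb\in E^1\otimes B$. Choose a number field $F$
such that the irreducible components of $\Spec(B\otimes F)$ are geometrically
irreducible. Let $\mathfrak o$ be its ring of integers, and fix a prime $\wp$ of
$\mathfrak o$ above each rational prime $p$.

The element $b_L$ is a homomorphism $B\otimes\mathfrak o\to\mathfrak o$. Choose a
minimal prime $\mathfrak p$ contained in its kernel and put
$A=(B\otimes\mathfrak o)/\mathfrak p$. This is a domain containing
$\mathfrak o$, with geometrically irreducible generic fiber. For each $p$ let
$\m$ be the kernel of $A\to\mathfrak o\to\mathfrak o/\wp$, and choose a prime
$\q_p\subset\m$ which is minimal over $\wp A$. The \emph{type} of $L$ is the
collection $(V,\mathfrak p,(\q_p)_p)$. There are finitely many possibilities for
$V$, for $\mathfrak p$, and for each $\q_p$. For all but finitely many $p$ the
fiber $\Spec A/\wp A$ is irreducible \cite[Th\'eor\`eme 9.7.7]{EGA}, and then
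there is only one possibility for $\q_p$. So there are finitely many types.

Let $L$ and $L'$ have the same type. Fix $p$, write $\q=\q_p$, and let $R$ and
$R'$ be the completions of $A$ at the maximal ideals $\m$ and $\m'$ belonging to
$L$ and $L'$. Put
\[
\OO=R\otimes_AA_\q\otimes_AR'.
\]
Since $\q\subset\m\cap\m'$, the ring $\OO$ is faithfully flat over $A_\q$. The
ring $A_\q$ is a local domain of characteristic zero with $p\in\q$, so it is
faithfully flat over $\Z_{(p)}$. Hence so is $\OO$.

The DGA $E^{b_L}$ is equivalent to $C^*(L;\Z)$. Since it is free of finite rank
over $\Z$, its bar-cobar resolution is cofibrant, and the equivalence is
realized by an $A_\infty$-quasi-isomorphism $E^{b_L}\to C^*(L;\Z)$. Over $R$, the
difference $\bb-b_L$ is a Maurer--Cartan element of $E^{b_L}\otimes R$ with
coefficients in $\m R$. Let $\mathcal H=H^*\bigl((E\otimes A)^{\bb}\bigr)$. The
ring $R$ is flat over $A$ and over $\Z$, so Lemma \ref{l:rigid}$(1)$ gives
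\[
\mathcal H\otimes_AR\cong H^*(L;\Z)\otimes R,
\qquad\text{and likewise}\qquad
\mathcal H\otimes_AR'\cong H^*(L';\Z)\otimes R'.
\]
Extending scalars to $\OO$ proves $(1)$.

In the situation of $(2)$, Lemma \ref{l:rigid}$(2)$ gives invertible elements
$g\in E^0\otimes R$ and $g'\in E^0\otimes R'$ which are closed morphisms
$b_L\to\bb$ and $b_{L'}\to\bb$. So $g'^{-1}g$ is an isomorphism
$b_L\to b_{L'}$ over $\OO$. Let $H=H^0(E^{b_L,b_{L'}})$. As $H^0(L;\Z)=\Z$, the
module $H\otimes\OO$ is free on the class of $g'^{-1}g$. This holds for every
$p$, so $H\cong\Z$. Over each $\OO$ a generator of $H$ is a unit multiple of an
isomorphism. By faithful flatness it induces isomorphisms on the cohomology of
all stalks, and so $\F_L\cong\F_{L'}$.
\end{proof}

\subsection{Proof of Theorem \ref{t:finite}$(1)$}\label{s:pfrings}
Fix a filling $L$ and let $L'$ range over the fillings of the same type. By
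Proposition \ref{p:types}$(1)$ and the remark after it, $H^*(L';\Z)$ and
$H^*(L;\Z)$ are isomorphic as graded groups.

Let $H'$ and $H$ be the quotients of these rings by torsion. They too become
isomorphic over each $\OO$. Consider the affine $\Z$-schemes of graded ring
automorphisms of $H$ and of graded ring isomorphisms $H\to H'$. Let $G$ and $I$
be their flat closures, obtained by dividing the coordinate rings by
$\Z$-torsion. Then $G$ is a flat affine group scheme of finite type acting on
$I$. Dividing by $\Z$-torsion commutes with flat base change, so
$I_\OO\cong G_\OO$ equivariantly for each $p$. By faithfully flat descent $I$ is
an fppf $G$-torsor, and $H'$ is the twist of $H$ by $I$. For a flat affine group
scheme $G$ of finite type over $\Z$, the set $H^1_{\mathrm{fppf}}(\Z,G)$ is
finite \cite[Proposition 5.1]{GMB}. So there are finitely many rings $H'$.

Finally, two products on a finitely generated group which agree modulo torsion
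differ by a bilinear map into the torsion subgroup. There are only finitely many
such maps.\qed

\section{Simply connected fillings}\label{S:sc}
We now pass from the map \eqref{e:micro} to the topology of the pair
$(L,\Lambda)$. Until Section \ref{s:pfdiffeo}, $\Lambda$ may be any non-empty
finite complex. A \emph{space under $\Lambda$} is a space $M$ with a map from
$\Lambda$, which we may take to be a cofibration. Maps and homotopies under
$\Lambda$ are relative to $\Lambda$. If $M$ is simply connected, its
rationalization $M_\Q$ is again a space under $\Lambda$.

\subsection{The rational homotopy type}
The absolute case of the next lemma is \cite[Theorem A]{CPRW}, and we use the
same splitting.

\begin{lma}\label{l:rational}
Let $M$ and $M'$ be simply connected finite complexes under $\Lambda$. Given an
equivalence of DGAs $C^*(M;\Q)\simeq C^*(M';\Q)$ over $C^*(\Lambda;\Q)$, there is
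a homotopy equivalence $M'_\Q\to M_\Q$ under $\Lambda$ which induces the same
isomorphism on cohomology.
\end{lma}

\begin{proof}
Replace cochains by polynomial forms \cite[\S10]{FHT}. Choose a base point in
$\Lambda$, and let $\Omega$ be the ideal of forms on $\Lambda$ which vanish
there. Use the given equivalence to identify the reduced cohomologies of $M$ and
$M'$ with one graded space $H$. The dual $U$ of $H[1]$ lies in negative degrees.
Let $T=\bigoplus_{j\ge1}U^{\otimes j}$, let $\LL\subset T$ be the free graded Lie
algebra on $U$, and consider the differential graded Lie algebras
\[
\mathfrak h=\Der^+(\LL)\ltimes(\LL\otimes\Omega)\ \subset\
\mathfrak g=\Der^+(T)\ltimes(T\otimes\Omega).
\]
Here $\Der^+$ denotes derivations which increase word length, and the
differential is that of $\Omega$. Give a derivation the weight by which it
increases word length, and an element of $T\otimes\Omega$ its word length.
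Weights are positive, and only finitely many occur in each degree.

We use the standard dictionary, see \cite[Chapters 10--11]{LV} and \cite{FHT}. A
Maurer--Cartan element of $\mathfrak g$ is a minimal $A_\infty$-structure on $H$
together with an $A_\infty$-morphism to $\Omega$. Two of them are gauge
equivalent exactly when an $A_\infty$-isomorphism with identity linear part
intertwines the morphisms up to homotopy. The same holds for $\mathfrak h$ and
$C_\infty$-structures. In that case the two components describe the Quillen
model of a simply connected rational space and a map from $\Lambda$ to it.
Homotopy transfer assigns to $M$ and $M'$ Maurer--Cartan elements
$x,x'\in\mathfrak h$, which by hypothesis are gauge equivalent in $\mathfrak g$.
We must show that they are gauge equivalent in $\mathfrak h$.

By the Poincar\'e--Birkhoff--Witt theorem $T=\LL\oplus N$, where $N$ is spanned
by symmetrized products of at least two elements of $\LL$. The space $N$ is
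stable under $\Der(\LL)$, and in particular under brackets with $\LL$. It
follows that a derivation of $T$ which maps $U$ into $N$ maps $\LL$ into $N$.
Let $\mathfrak n$ be the sum of $N\otimes\Omega$ and the space of these
derivations. Since $\Omega$ is graded commutative,
\[
\mathfrak g=\mathfrak h\oplus\mathfrak n,\qquad
d\mathfrak n\subset\mathfrak n,\qquad
[\mathfrak h,\mathfrak n]\subset\mathfrak n .
\]
By induction on weight, the gauge transformation from $x$ to $x'$ factors as
$e^\nu e^\eta$ with $\nu\in\mathfrak n^0$ and $\eta\in\mathfrak h^0$. Replace $x$
by $e^\eta\cdot x$. Then
\[
x'-x=\sum_{j\ge0}\frac{\operatorname{ad}_\nu^j(w)}{(j+1)!},
\qquad w=[\nu,x]-d\nu\in\mathfrak n .
\]
The lowest weight component of $w$ equals that of $x'-x\in\mathfrak h$. Hence
$w=0$ and $x'=x$.
\end{proof}

\subsection{Integral forms of a rational homotopy type}
We need two lemmas on unipotent automorphisms.

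\begin{lma}\label{l:orbits}
Let a group $G$ act by unipotent maps on a finite dimensional $\Q$-vector space
$W$. Let $\Gamma\subset G$ be a subgroup which preserves a lattice $W_\Z$ and
contains a positive power of every element of $G$. Then each $G$-orbit meets
$W_\Z$ in finitely many $\Gamma$-orbits.
\end{lma}

\begin{proof}
We use induction on $\dim W$. By Kolchin's theorem $G$ fixes a line $\ell$
pointwise. By the statement for $W/\ell$, it suffices to consider lattice points
of the orbit which lie over one point of $W/\ell$. These differ by elements of
the stabilizer of that point, which acts on the line above it by translations.
If all the translations are zero, there is at most one such lattice point.
Otherwise $\Gamma$ contains a non-zero translation of this line, and the lattice
points on it form finitely many orbits under that translation.
\end{proof}

\begin{lma}\label{l:power}
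Let $P$ be a simply connected space under $\Lambda$ with $\bigoplus_j\pi_j(P)$
finitely generated. Let $g$ be a self-equivalence of $P_\Q$ under $\Lambda$
which is unipotent on $\pi_*(P)\otimes\Q$. Then some positive power of $g$ is
the rationalization of a self-equivalence of $P$ under $\Lambda$.
\end{lma}

\begin{proof}
Write $\Aut(P)$ for the group of homotopy classes of self-equivalences under
$\Lambda$. We use induction on the length of the Postnikov tower. Let $P\to P'$
be its last stage, with fiber $K(\pi,m)$. As a space under $\Lambda$, $P$ is
classified by a class $\kappa\in H^{m+1}(P',\Lambda;\pi)$. Obstruction theory
gives an exact sequence, compatible with rationalization,
\[
H^m(P',\Lambda;\pi)\to\Aut(P)\to
\{(\gamma,\alpha)\in\Aut(P')\times\Aut(\pi)\colon\gamma^*\kappa=\alpha_*\kappa\}\to1,
\]
in which conjugation acts on the first term in the natural way.

A unipotent rational matrix has an integral power. By this and the induction
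hypothesis, after passing to a power, $g$ induces the rationalization of a pair
$(\gamma,\alpha)\in\Aut(P')\times\Aut(\pi)$. This pair fixes $\kappa$ modulo the
finite torsion subgroup, so a power of it fixes $\kappa$. After passing to a
further power we thus have $g=u\cdot\tilde\gamma_\Q$, with
$\tilde\gamma\in\Aut(P)$ and $u\in H^m(P',\Lambda;\pi\otimes\Q)$. If $S$ denotes
the action of $\tilde\gamma$ on this vector space, then
\[
g^r=(u+Su+\dots+S^{r-1}u)\cdot\tilde\gamma^r_\Q .
\]
Since $S$ is an automorphism of the integral lattice, the sequence $S^ju$ is
periodic and of finite order modulo the lattice. So the sum is integral for a
suitable $r>0$.
\end{proof}

\begin{prp}\label{p:homotopy}
Let $M_1,M_2,\dots$ be simply connected finite complexes under $\Lambda$ of
bounded dimension. If the DGAs $C^*(M_i;\Z)$ are all equivalent over
$C^*(\Lambda;\Z)$, then infinitely many of the $M_i$ are mutually homotopy
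equivalent under $\Lambda$.
\end{prp}

\begin{proof}
Put $C=C_*(M_1,\Lambda;\Z)$. The given equivalences yield isomorphisms
$c_i\colon C\to C_*(M_i,\Lambda;\Z)$ in the derived category of abelian groups.
By Lemma \ref{l:rational} they also yield equivalences
$\phi_i\colon(M_i)_\Q\to(M_1)_\Q$ under $\Lambda$. Put
$\phi_{ij}=\phi_j^{-1}\phi_i$ and
\[
u_{ij}=c_j^{-1}(\phi_{ij})_*c_i\in GL\bigl(H_*(C;\Q)\bigr).
\]
The $u_{ij}$ are compatible with the identity maps on the outer terms of the
exact sequence $H_*(M_1;\Q)\to H_*(C;\Q)\to H_{*-1}(\Lambda;\Q)$. So they
generate a group of unipotent maps.

We prove the following by induction on $k$, allowing ourselves to pass to
subsequences and to change the $c_i$.
\begin{quote}
There are maps $p_i\colon M_i\to P$ under $\Lambda$ to a single space $P$, each
of them a $k$-th Postnikov section, with the following property. If $g_{ij}$ is
the self-equivalence of $P_\Q$ induced by $\phi_{ij}$, then the group $G$
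generated by the pairs $(g_{ij},u_{ij})$ acts by unipotent maps on
$\pi_*(P)\otimes\Q$ and on $H_*(C;\Q)$.
\end{quote}
For $k=1$ the space $P$ is contractible. Assume the statement for $k$. The maps
$v_i=(p_i)_*c_i$ lie in the finitely generated group of derived morphisms
$C\to C_*(P,\Lambda;\Z)$. The rationalization of this group is
\[
W=\Hom\bigl(H_*(C;\Q),H_*(P,\Lambda;\Q)\bigr),
\]
and in $W$ we have $v_j=g_{ij}v_iu_{ij}^{-1}$. An equivalence which is unipotent
on rational homotopy is unipotent on the minimal model, hence on
$H_*(P,\Lambda;\Q)$. So $G$ acts on $W$ by unipotent maps.

Let $\Gamma\subset G$ consist of the rationalizations of pairs
$(\gamma,a)\in\Aut(P)\times\Aut(C)$. The complex $C$ is the sum of its shifted
homology groups, so a unipotent automorphism of $H_*(C;\Q)$ has a power which
comes from $\Aut(C)$. Together with Lemma \ref{l:power}, this shows that
$\Gamma$ contains a positive power of each element of $G$. By Lemma
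\ref{l:orbits} we may pass to a subsequence and replace $(p_i,c_i)$ by
$(\gamma_ip_i,c_ia_i^{-1})$, where $(\gamma_i,a_i)$ represents an element of
$\Gamma$, so that all $v_i$ agree in $W$. The new pairs $(g_{ij},u_{ij})$ still
lie in $G$. Since torsion subgroups are finite, we may assume that all $v_i$ are
equal to one morphism $v$.

Now $C_*(P,M_i;\Z)\cong\cone(v)$, compatibly with the maps from
$C_*(P,\Lambda;\Z)$ and to $C[1]$. The pair $(P,M_i)$ is $(k+1)$-connected, so
the relative Hurewicz theorem identifies $\pi_{k+1}(M_i)$ with
$\pi=H_{k+2}(\cone(v))$. The relative Postnikov invariant of $M_i$ in
$H^{k+2}(P,\Lambda;\pi)$ is the composition
\[
C_*(P,\Lambda;\Z)\to\cone(v)\to\pi[k+2],
\]
which does not depend on $i$. So the $(k+1)$-st Postnikov sections of the $M_i$
are identified with a single space under $\Lambda$, lying over $P$, whose top
homotopy group is $\pi$. The equivalence induced by $\phi_{ij}$ acts on the
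exact sequence
\[
H_{k+2}(P,\Lambda;\Q)\to\pi\otimes\Q\to H_{k+1}(C;\Q),
\]
by $g_{ij}$ on the left and by $u_{ij}$ on the right. Hence the group generated
by these equivalences acts by unipotent maps on $\pi\otimes\Q$ as well. This
completes the induction.

Take $k$ larger than the dimensions of all $M_i$. Then $p_i$ lifts through $p_j$
to a map $M_i\to M_j$ under $\Lambda$. This map is an isomorphism on homology,
so it is a homotopy equivalence under $\Lambda$.
\end{proof}

\subsection{Proofs of Theorem \ref{t:finite}$(2)$, $(3)$ and Corollary \ref{c:loops}}\label{s:pfdiffeo}
Suppose that there were infinitely many simply connected fillings, pairwise
inequivalent under $\Lambda$. By Proposition \ref{p:types}$(2)$, infinitely many
of them would have the same sheaf up to shift. By \eqref{e:micro} their cochain
algebras would be equivalent over $C^*(\Lambda;\Z)$. This contradicts
Proposition \ref{p:homotopy}, and $(2)$ follows.

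For $(3)$, fix a simply connected filling $L$. Consider the fillings $L'$ with a
homotopy equivalence $h\colon L'\to L$ which is the identity near $\Lambda$. For
$n\ge5$ there is the smooth surgery exact sequence relative to the boundary
\cite[Chapter 10]{Wa},
\[
L_{n+1}(\Z)\to\mathcal S(L\ \mathrm{rel}\ \Lambda)\to[L/\Lambda,G/O].
\]
The first group acts by connected sum with homotopy spheres, so its orbits are
finite. The map $[L/\Lambda,G/O]\to KO(L,\Lambda)$ has finite fibers, because
the homotopy groups of $G$ are finite. Up to sign, it takes the normal invariant
of $h$ to the difference class $\delta$ of $TL$ and $(h^{-1})^*TL'$, where the
two bundles are identified along $\Lambda$.

Both $L$ and $L'$ are Lagrangian and $TX$ is a trivial complex bundle. So the
complexifications of $TL$ and $TL'$ have trivializations which agree along
$\Lambda$. Thus $\delta\otimes\C=0$, and therefore $2\delta=0$. The group
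$KO(L,\Lambda)$ is finitely generated, so only finitely many $\delta$ occur.
Hence the $L'$ represent finitely many elements of the structure set. Together
with $(2)$ this proves $(3)$.

Finally, let a Legendrian loop induce the diffeomorphism $\varphi$ of $\Lambda$.
The loop gives an exact Lagrangian cylinder \cite[Appendix A]{E-JEMS}. Attaching
it to $L$ gives a filling $L_\varphi$, which as a manifold is $L$ with the
parametrization of its boundary changed by $\varphi$. Two fillings $L_\varphi$
and $L_\psi$ are diffeomorphic relative to $\Lambda$ exactly when $\varphi$ and
$\psi$ lie in the same coset of the subgroup of classes which extend to $L$. By
$(3)$ there are finitely many cosets.\qed

\begin{rmk}
Proposition \ref{p:types}$(2)$ only requires $H_1(L;\Z)=0$, and the plus
construction does not change cochains. So the same proof shows that the plus
constructions of the fillings with perfect fundamental group fall into finitely
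many homotopy types under $\Lambda$. The argument says nothing about the perfect
group itself.
\end{rmk}

\end{document}
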